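\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{lemm}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\g{\mathfrak{g}}
\def\h{\mathfrak{h}}
\def\n{\mathfrak{n}}
\def\m{\mathfrak{m}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\End{\mathrm{End}}
\def\Hom{\mathrm{Hom}}
\def\Ad{\mathrm{Ad}}
\def\Dp{D_{\mathrm{pst}}}
\begin{document}
\begin{center}
{\LARGE\bf Hypergeometric series of higher order and the finiteness of their special points}
\footnote{Math. classification: 14C30, 14D07, 33C20, 14F30}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{abstract}
The Gauss series $F(\frac16,\frac56,1|z)$ has infinitely many CM points. We study the analogous points for the series ${}_nF_{n-1}(\alpha_1,\ldots,\alpha_n;1,\ldots,1|z)$ with $n\ge4$ and rational $0<\alpha_i<1$. For all but finitely many of these series we prove that only finitely many fibers over $\bar\Q$ of the associated family carry additional absolute Hodge cycles, as the Zilber--Pink conjecture predicts. The result covers the Dwork families of all large degrees and of all prime degrees $\ge 11$. The proof is $p$-adic and uses neither heights nor isogeny estimates.
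\end{abstract}
{\small\tableofcontents}

\section{Introduction}
The arithmetic of the Gauss series at algebraic points is governed by complex multiplication, see J. Wolfart \cite{wo}. H. Movasati and S. Reiter \cite{mr} expressed this in terms of Hodge cycles. They studied a pencil of cubic fourfolds whose Picard--Fuchs equation comes from $F(\frac56,\frac16,1|z)$, and found that the fibers with additional Hodge cycles correspond to CM points and produce special values of the series. There are infinitely many such fibers.

For hypergeometric equations of higher order one expects the opposite. The Zilber--Pink conjecture for variations of Hodge structure, see \cite{bku}, predicts that only finitely many fibers carry additional Hodge cycles. G. Baldi, B. Klingler and E. Ullmo \cite{bku} treated Hodge loci of positive dimension, but their method does not reach isolated points. A. Cadoret and A. Tamagawa \cite{ct} proved finiteness, on the $\ell$-adic side, for points of bounded degree. Without a bound on the degree, finiteness has been obtained for curves in some Shimura varieties, most recently $Y(1)^3$ \cite{pa} and $\mathcal A_2$ \cite{oa1}. The usual strategy there needs isogeny estimates for abelian varieties, and these have no known analogue for families of Calabi--Yau type. See \cite{cy} for a recent discussion of isolated points in such families. In this article we prove finiteness for almost all hypergeometric families of this type.

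Let $n\ge4$ and let $\alpha=(\alpha_1,\ldots,\alpha_n)$ be rational numbers in $(0,1)$ with least common denominator $m$. The series
$$
F(\alpha|z)=\sum_{k\ge0}\frac{(\alpha_1)_k\cdots(\alpha_n)_k}{k!^n}z^k
$$
is, up to a power of $2\pi i$, a period of the variety
\begin{equation}\label{fam}
U_z:\ (1-y_1^m)(1-y_2^m)\cdots(1-y_n^m)=z,\qquad z\ne0,1.
\end{equation}
It belongs to an eigenspace $V_\alpha(z)\subset H^{n-1}(U_z)$ of dimension $n$ with Hodge numbers $1,1,\ldots,1$. We call $z\in\C\setminus\{0,1\}$ {\it special} if some tensor power of $\End(V_\alpha(z))$ contains an absolute Hodge cycle with coefficients in $\Q(\zeta_m)$, for instance an algebraic cycle, which is not invariant under monodromy.

For $u$ prime to $m$ let $u\alpha$ be the tuple of fractional parts of the $u\alpha_i$. We write $\beta\equiv\gamma$ if two tuples differ by a permutation.

\begin{theo}\label{main}
The set of special points is finite in each of the following cases:
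\begin{enumerate}
\item $n\ge n_0$ and $\alpha$ is arbitrary, where $n_0$ is an absolute constant;
\item there is $u$ prime to $m$ with $u^i\alpha\not\equiv\pm\alpha$ for $0<i<n^2$, a condition which for given $n$ holds for all but finitely many $\alpha$;
\item $\alpha=(\frac1m,\frac2m,\ldots,\frac{m-1}m)$ and $m\ge11$ is prime.
\end{enumerate}
In particular it is finite for all but finitely many pairs $(n,\alpha)$ with $n\geq 4$.
\end{theo}

The tuple $(\frac1m,\ldots,\frac{m-1}m)$ belongs to the Dwork family $x_1^m+\cdots+x_m^m=m\lambda x_1\cdots x_m$, $z=\lambda^{-m}$, or more precisely to the part of its cohomology which is invariant under the diagonal symmetries. So the first part covers this family in every large degree. We have not computed $n_0$, and the theorem leaves finitely many $\alpha$ undecided.

Theorem \ref{main} is unconditional. It has the following conditional consequences.

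\begin{coro}\label{cor}
Let $\alpha$ be as in Theorem \ref{main}.
\begin{enumerate}
\item Suppose that $u\alpha\equiv\alpha$ for all $u$, so that $V_\alpha$ is the complexification of a rational variation of Hodge structure. If Hodge cycles are absolute Hodge, then the Hodge locus of this variation is finite.
\item If Grothendieck's period conjecture holds for the varieties (\ref{fam}), then $F(\alpha|z)$ is transcendental for all but finitely many algebraic $z$ with $|z|<1$. Unless $n$ is odd and $-\alpha\equiv\alpha$, the values $F,F',\ldots,F^{(n-1)}$ at these points are algebraically independent.
\end{enumerate}
\end{coro}

A proof of the first hypothesis has been announced in \cite{go}, and results on the second in \cite{oa2}. We do not use them.

The proof of Theorem \ref{main} takes place at one prime $p\nmid m$ and has two steps. The first shows that all special points lie in a single finite extension of $\Q_p$. The key observation is that a highly ramified special point has many conjugates close to it, because of the growth of the solutions of the Picard--Fuchs equation. The second step treats the points of a fixed $p$-adic field, and needs Frobenius to have no eigenvalue of large multiplicity. For large $n$ we obtain this by taking $p$ {\it small} compared with $n$: normalized hypergeometric sums over $\F_q$ are bounded by $\sqrt q$, whatever the rank.

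Several ideas come from other work. Frobenius centralizers and functional transcendence are combined as by B. Lawrence and A. Venkatesh \cite{lv}. The use of Frobenius lifts and ramification for unlikely intersections goes back to R. Coleman \cite{co} and A. Buium \cite{bu}, and has been developed for tori and abelian varieties by N. Dogra and S. Pandit \cite{do,dp}. Close conjugates of torsion points were used by J. Boxall \cite{bo}. The positivity argument in Lemma \ref{mult} is that of Drinfeld and Vl\u adu\c t \cite{dv}.

In \S\ref{s2} we describe the family (\ref{fam}), determine its correspondences and state the form of the Ax--Schanuel theorem that we need. In \S\ref{s3} we carry out the first step and derive a criterion for finiteness. In \S\ref{s4} we verify the criterion and prove the first two parts of Theorem \ref{main} and Corollary \ref{cor}. The third part is proved in \S\ref{s5}.

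\section{Families of varieties and special points}\label{s2}
\subsection{The hypergeometric family}\label{family}
Put $S=\PP^1\setminus\{0,1,\infty\}$ and $x_i=1-y_i^m$. The group $\mu_m^n$ and the permutations of the coordinates act on $U_z$. For $\beta\in(\frac1m\Z\cap(0,1))^n$ let $V_\beta(z)\subset H^{n-1}(U_z)$ be the eigenspace of $\mu_m^n$ which contains the logarithmic form
$$
\omega_\beta=y_1^{-m\beta_1}\cdots y_n^{-m\beta_n}\,\frac{dx_1}{x_1}\wedge\cdots\wedge\frac{dx_{n-1}}{x_{n-1}}.
$$
For $|z|<1$ its integral over the torus $|x_i|=|z|^{1/n}$, with the principal branches of the $y_i$, is $(2\pi i)^{n-1}F(\beta|z)$. The local system $V_\beta$ is the multiplicative convolution of the rank one systems $(1-x)^{-\beta_i}$. We use the following standard facts, see \cite{ka} \S8.4 and \cite{bh}.
\begin{enumerate}
\item $V_\beta$ has rank $n$. The eigenspace vanishes in all other degrees and is the same with and without compact supports. Hence $V_\beta$ is pure of weight $n-1$, and the cup product makes $V_{-\beta}$ its dual.
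\item The Picard--Fuchs operator of $\omega_\beta$ is $D^n-z\prod(D+\beta_i)$, $D=z\frac d{dz}$. Its exponents at $0$, $1$ and $\infty$ are
\begin{equation}\label{exp}
\{0,\ldots,0\},\qquad\{0,1,\ldots,n-2,\ n-1-\textstyle\sum\beta_i\},\qquad\{\beta_1,\ldots,\beta_n\}.
\end{equation}
The monodromy at $1$ is a pseudo-reflection. At $0$ and $\infty$ it has one Jordan block for each eigenvalue. The block at $0$ forces all Hodge numbers to be one, and $\omega_\beta$ spans $F^{n-1}$.
\item The Lie algebra $\g_\beta\subset\End(V_\beta)$ of the algebraic monodromy group is $\mathfrak{sl}_n$ if $-\beta\not\equiv\beta$. Otherwise it is $\mathfrak{sp}_n$ for even $n$ and $\mathfrak{so}_n$ for odd $n$. The projective monodromy group is Zariski dense in the adjoint group.
\end{enumerate}
Let $M(z)$ be the sum of all the $V_\beta(z)$. It is defined over $\Q$. From now on $\beta$ and $\gamma$ denote tuples of the form $u\alpha$. We write $\g$ for the common type of the $\g_\beta$ and $G$ for its adjoint group.

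\subsection{Absolute Hodge cycles}\label{ah}
Let $\cG_z$ be the $\Q$-group which fixes the absolute Hodge cycles in all tensor constructions on $M(z)$. It is reductive, contains the Mumford--Tate group, commutes with the automorphisms of $U_z$ described above, and preserves the cup product up to a scalar. It is compatible with conjugation of $z$. For algebraic $z$, an open subgroup of the Galois group acts on $M(z)\otimes\Q_p$ through $\cG_z$. For all this see \cite{dmos}.

The point $z$ is special if and only if the projection of $\mathrm{Lie}\,\cG_z$ to $\g_\alpha(z)$, modulo scalars, is not surjective. Since $\cG_z$ is defined over $\Q$, the same then holds for every $\g_\beta(z)$. The special points form a countable set, stable under $\mathrm{Aut}(\C)$, so they are algebraic.

A {\it Hodge element} of $\g$ is an element with eigenvalues $\frac{n-1}2,\frac{n-3}2,\ldots,-\frac{n-1}2$. A subalgebra $\n\subsetneq\g$ is {\it admissible} if it is the Lie algebra of a reductive subgroup, equals its own normalizer, and contains a Hodge element. Let $\m\cong\g/\n$ be its orthogonal complement for the Killing form. Put
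$$
c(\n)=\min_X\tfrac12(\dim\m-\dim\m^X),
$$
where $X$ runs over the Hodge elements of $\n$ and $\m^X$ is the kernel of $\mathrm{ad}\,X$.

For an integer $l$ let $\cW_\beta=\bigwedge^l\g_\beta$, regarded as a vector bundle with its Gauss--Manin connection and Hodge filtration. The {\it codimension} of a vector $w\in F^0\cW_\beta(z)$ is the rank of
$$
\g_\beta(z)\to\cW_\beta(z)/F^0,\qquad \xi\mapsto \xi w.
$$
For $l=\dim\n$ we denote by $\det\n$ a generator of $\bigwedge^l\n$.

\begin{lemm}\label{codim}
If $\n$ is admissible then $c(\n)\ge2$. If moreover $\n\subset\g_\beta(z)$ contains a Hodge element which defines the Hodge filtration, then $\det\n$ lies in $F^0$ and has codimension at least $c(\n)$.
\end{lemm}
\begin{proof}
Grade $\g$ by a Hodge element of $\n$. The weights on $\n$ and on $\m$ are symmetric about $0$. So $\det\n$ has weight $0$, and $\xi\mapsto \xi\det\n$ is a graded map which is injective on $\m$. This gives the second statement.

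The space $\m+[\m,\m]$ is a non-zero ideal, hence equal to $\g$. If the negative part of $\m$ had dimension $\le1$, then $\g$ would have at most one negative weight. But $-1$ and $-2$ both occur.
\end{proof}

\subsection{Correspondences between Picard--Fuchs equations}
We say that $(\beta,z)$ and $(\gamma,z')$ are {\it related} if $\gamma\equiv\pm\beta$ and $z'=z$. When $\alpha_1=\cdots=\alpha_n$ we also allow $z'=1/z$. In that case $y(z)\mapsto z^{-\beta_1}y(1/z)$ preserves the Picard--Fuchs equation.

\begin{lemm}\label{corr}
Let $B$ be a smooth irreducible curve and $z_1,z_2:B\to S$ non-constant maps such that $z_1^*\g_\beta\cong z_2^*\g_\gamma$ as local systems of Lie algebras. Then $(\beta,z_1(b))$ and $(\gamma,z_2(b))$ are related for all $b\in B$.
\end{lemm}
\begin{proof}
After replacing $\gamma$ by $\pm\gamma$ and $B$ by a finite cover we have $z_1^*V_\beta\cong z_2^*V_\gamma$. Call such a curve a {\it correspondence} from $\beta$ to $\gamma$. By the theorem of the fixed part the isomorphism preserves $F^{n-1}$. So the two pulled back equations differ only by multiplication of the unknown by a function. In particular their exponents agree up to translation at each point of the completion of $B$.

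We first construct an invariant. By Wilczynski's theory \cite{wi}, an equation of order $n$, up to such multiplications, determines a projective connection and differentials $\Theta_k$ of degree $k$, $3\le k\le n$. They are compatible with pull-back, and are given by differential polynomials without constant term in the coefficients. The $\Theta_k$ all vanish only for symmetric powers of second order equations, so in our case some $\Theta_k$ is non-zero. In the coordinate $\log z$ the lower coefficients of our equation are $O(z)$. Hence the projective connection is $O(z)$ and $\Theta_k\sim az^j(d\log z)^k$ with $j\ge1$. In the coordinate $w=\int\Theta_k^{1/k}\sim a'z^{j/k}$ the projective connection is $P\,dw^2$ with $P\sim a''w^{-2}$, $a''\ne0$, because the Schwarzian of $\log w$ is $1/2w^2$. Thus $J_\beta=P^k$ is a non-constant rational function, and $J_\beta(z_1)=J_\beta(z_2)$ on every correspondence from $\beta$ to itself.

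These self-correspondences therefore form a finite equivalence relation. Let $\pi_\beta:\PP^1\to\PP^1$ be the quotient map, $\nu$ its degree and $e_x$ its ramification indices. Up to translation, the exponents at $x$ divided by $e_x$ depend only on $\pi_\beta(x)$. At a point of $S$ the exponents are $0,1,\ldots,n-1$. By (\ref{exp}), those at $1$ have diameter $\ge n-2$ and are not in arithmetic progression, and those at $\infty$ have diameter $<1$. It follows that:
\begin{itemize}
\item the fibers through $0$ and $1$ are contained in $\{0,\infty\}$ and $\{1,\infty\}$ respectively;
\item points of $S$ in the same fiber have the same index;
\item if $\infty$ lies in the fiber of another point $x\ne0$, then $e_\infty<e_x$.
\end{itemize}
If $0$ and $1$ are totally ramified, there is no other ramification, and the fiber through $\infty$ shows that $\nu=1$. Otherwise $\infty$ shares a fiber with $0$ or $1$. By the Hurwitz formula there is then exactly one ramification point in $S$, and it has index $2$. It is alone in its fiber, so $\nu=2$, and $\infty$ shares its fiber with $0$. Then all $\beta_i$ are equal and $\pi_\beta$ is the quotient by $z\mapsto1/z$.

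A correspondence from $\beta$ to $\gamma$ induces an isomorphism of the two quotients which respects the exponents. The exponents single out the points $0,1,\infty$ if $\nu=1$, and the images of $0,1,-1$ if $\nu=2$. So the isomorphism is the identity. The exponents at $\infty$ show that $\gamma$ is a translate of $\beta$ up to order, and those at $1$ that $\sum\beta_i=\sum\gamma_i$. Hence $\gamma\equiv\beta$.
\end{proof}

\subsection{Ax--Schanuel Theorem}
We use Theorem A of \cite{bcfn}, in the following special case.

\begin{theo}\label{as}
Let $P\to B$ be a principal bundle with flat connection whose structure group $H$ is semisimple and equal to the Galois group of the connection. Let $Z\subset P$ be an irreducible algebraic subvariety, and $Z'$ an irreducible analytic subvariety of the intersection of $Z$ with a leaf. If $\dim Z<\dim Z'+\dim H$, then $Z'$ projects into a subvariety of $B$ on which the Galois group is smaller than $H$.
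\end{theo}

\begin{prop}\label{arc}
Let $z_1(s),\ldots,z_k(s)\in S(\C[[s]])$ be non-constant, with the pairs $(\beta_i,z_i(0))$ pairwise unrelated. Let $E$ be a finite dimensional vector space, and $u_i$ a linear map from $E$ to the horizontal sections of $z_i^*\cW_{\beta_i}$. Let $Y\subset\PP(E)$ be a subvariety and $[e(s)]\in Y(\C[[s]])$. Suppose that each $u_i(e(s))$ lies in $F^0$ and has codimension $\ge c$ at $s=0$. Then $\dim Y>k(c-1)$.
\end{prop}
\begin{proof}
Let $P\to S^k$ be the product of the $G$-bundles of frames of the $\g_{\beta_i}$. Let $B\subset S^k$ be an irreducible subvariety containing the arc $(z_i(s))$. Its monodromy algebra surjects onto each factor $\g$, since no $z_i$ is constant. It surjects onto each pair of factors, by Goursat's lemma and Lemma \ref{corr}. As $\g$ is perfect, it is all of $\g^k$.

Lift the arc horizontally to an arc $(g_i(s))$ in $P$, and let $Z$ be its Zariski closure. The lifted arc lies in a positive dimensional analytic branch of the intersection of $Z$ with a leaf. Theorem \ref{as} gives $\dim Z\ge1+k\dim G$.

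On the other hand, the $z_i(s)$ and $[e(s)]$ generate a field of transcendence degree at most $k+\dim Y$. In the horizontal frames $u_i$ is a constant matrix $A_i$. Over this field $g_i(s)$ satisfies the equations $g_iA_ie\in F^0$, whose Jacobian with respect to $g_i$ has rank $\ge c$. So each $g_i(s)$ adds at most $\dim G-c$ to the transcendence degree. Hence $\dim Z\le k+\dim Y+k(\dim G-c)$.
\end{proof}

\section{Hypergeometric functions over $p$-adic fields}\label{s3}
Fix a prime $p\nmid m$ and an embedding $\bar\Q\subset\C_p$. Let $K$ be the completed maximal unramified extension of $\Q_p$ and $\sigma$ its Frobenius. An element $\tau$ of the Weil group of $\Q_p$ has {\it degree} $j$ if it acts on $K$ as $\sigma^j$.

\subsection{Gauss--Manin connection and Frobenius}\label{frob}
Let $C$ be the projective Fermat curve $u^m+v^m=1$ over $\Z_p$. The map $z=u^m$ is a Galois cover of $\PP^1$ with group $\Delta=\mu_m^2$. We call the points above $0,1,\infty$ cusps, and we call $x\in C$ special if $z(x)$ is.

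The family (\ref{fam}) has a good model over $C$. Give $(\PP^1)^n$ the boundary formed by the divisors $y_i^m=1$ and $y_i=\infty$. As a logarithmic form, $dz/z$ vanishes only at the origin, where $1-z=\sum y_i^m+\cdots$. Blow up the origin, and perform the logarithmic blow-up which makes $z$ a morphism. We obtain a proper log smooth family over $(\PP^1,\{0,1,\infty\})$ whose fibers have multiplicities $1$ or $m$. Its normalized pull-back to $C$ has reduced fibers, so it is of Cartier type. The construction respects all our symmetries.

Relative log crystalline cohomology \cite{hk} now gives vector bundles $\cV_\beta$ on $C_{\Q_p}$ which extend the de Rham realizations of the $V_\beta$. They have logarithmic connections with nilpotent residues, and Frobenius isomorphisms from the Frobenius pull-back of $\cV_\beta$ to $\cV_{p\beta}$. The same then holds for $\g_\beta$ and $\cW_\beta$.

For $\bar x\in C(\bar\F_p)$ the fiber at the center of the residue disc of $\bar x$ is a $K$-vector space $H_\beta(\bar x)$. It carries the residue $N$ of the connection, which is zero unless $\bar x$ is a cusp, and a $\sigma$-linear bijection $\varphi:H_\beta(\bar x)\to H_{p\beta}(\bar x)$. On the whole open disc, with coordinate $t$, there is an analytic trivialization
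$$
T(x):H_\beta(\bar x)\otimes\C_p\to\cV_\beta(x)
$$
which is defined over $K$, is the identity at the center, and turns the connection into $d+N\frac{dt}t$. For $\tau$ of degree $j$ the map
$$
\Phi^j=\varphi^j\tau^{-1}:H_{p^{-j}\beta}(\tau\bar x)\to H_\beta(\bar x)
$$
is linear and depends only on $j$.

Let $x\in C(\bar\Q_p)$ be a point with reduction $\bar x$, not itself a cusp, and let $z=z(x)$. The semistable comparison theorem (\cite{be}, and \cite{nn} Proposition 3.18 for models of Cartier type) gives a functorial isomorphism
\begin{equation}\label{comp}
\Dp(M(z)\otimes\Q_p)\otimes K\cong\bigoplus H_\beta(\bar x),
\end{equation}
where the sum runs over all eigenspaces of $M(z)$. It respects $\varphi$, and it respects $N$ up to a non-zero factor. Under (\ref{comp}) the comparison with de Rham cohomology is the Hyodo--Kato map, and this map is $T(x)\exp(aN)$ for some $a\in\C_p$. Indeed, to construct it one extends $x$ to a map from a disc to $C$ and evaluates at a uniformizer the canonical trivialization of the pulled back connection (\cite{hk} \S5). That trivialization and the pull-back of $T$ differ by the exponential of a multiple of $N$.

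Now let $x$ be special. Apply $\Dp$ to the Galois stable subalgebra $\mathrm{Lie}\,\cG_z\otimes\Q_p$, project the result to the Lie algebra $\g(H_\beta(\bar x))$, and let $\h_\beta(x)$ be the normalizer of the image.

\begin{lemm}\label{h}
The $K$-subalgebras $\h_\beta(x)$ have the following properties.
\begin{enumerate}
\item $\h_\beta(x)$ contains $N$ and is admissible over $\C_p$. Its image under $T(x)$ contains a Hodge element which defines the Hodge filtration of $\cV_\beta(x)$.
\item $\varphi\h_\beta(x)=\h_{p\beta}(x)$, and $\Phi^j\h_{p^{-j}\beta}(\tau x)=\h_\beta(x)$ for $\tau$ of degree $j$.
\item They are compatible with $\Delta$, with permutations of $\beta$, and with the duality between $\beta$ and $-\beta$.
\end{enumerate}
\end{lemm}
\begin{proof}
The image is a proper reductive subalgebra, as one sees after extending scalars to $B_{\mathrm{dR}}$. It is normalized by $N$. The functor $D_{\mathrm{dR}}$ is a filtered fiber functor on the representations of $\cG_z$, so its filtration is split by a cocharacter. This provides the Hodge element. Since $\g$ is simple, the normalizer is proper. It is the sum of the image and its centralizer, so it is reductive and self-normalizing.

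The other statements follow from the properties of $\cG_z$ and the functoriality of (\ref{comp}), which gives $\tau\h_\beta(x)=\h_\beta(\tau x)$. The factors $\exp(aN)$ play no role because $N\in\h_\beta(x)$.
\end{proof}

We shall apply Proposition \ref{arc} to the following data:
\begin{itemize}
\item a smooth affinoid $Z$ over $\C_p$ with analytic maps $x_1,\ldots,x_k:Z\to C$;
\item a vector bundle $E$ on $Z$ with flat connection, and horizontal maps $u_i:E\to x_i^*\cW_{\beta_i}$;
\item a closed subspace $Y\subset\PP(E)$ with fibers of dimension $\le\delta$, where either $Y=\PP(E)$, or the connection is trivial and $Y=Z\times Y_0$.
\end{itemize}
A point of $Y$, represented by a vector $e$, is {\it $c$-good} if no $x_i$ is a cusp there, the pairs $(\beta_i,z(x_i))$ are pairwise unrelated, and each $u_i(e)$ lies in $F^0$ and has codimension $\ge c$.

\begin{coro}\label{fin}
If $\delta\le k(c-1)$, there is a finite set $\Xi\subset C(\C_p)$ such that at each $c$-good point some $x_i$ takes a value in $\Xi$.
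\end{coro}
\begin{proof}
The conditions $u_i(e)\in F^0$ define a closed analytic subset of the quasi-compact space $Y$. It has finitely many irreducible components, and the $c$-good points are Zariski open in it. Suppose that a component contains a $c$-good point and that no $x_i$ is constant on it. Then it has a smooth $c$-good point at which all $dx_i$ are non-zero. A formal arc in a general direction contradicts Proposition \ref{arc}, after an identification $\C_p\cong\C$. So on each such component some $x_i$ is constant.
\end{proof}

\subsection{Growth of horizontal sections}
Choose $q=p^f$ so that $\zeta_m$ and the cusps are rational over the unramified extension $\Q_q$ of degree $f$. Then the $q$-Frobenius acts on $\cV_\alpha$. Cover the formal completion of $C$ over $\Z_q$ by finitely many connected affine charts $\mathrm{Spf}\,R$ with an \'etale coordinate $t$ and Frobenius lift $t\mapsto t^q$. We require that a chart contains at most one cusp, given by $t=0$. We also fix bases of our bundles over $R[\frac1p]$, adapted to $F^0$, and use the maximum norm in these bases.

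The center of a residue disc is the point where $t$ takes a Teichm\"uller value $t_0$. Put $r(x)=\max(|t(x)-t_0|,\frac1p)$. This does not depend on the chart. Let $\cE$ be the completion of the fraction field of $R$ for the Gauss norm. For each non-zero $g$ in this fraction field,
\begin{equation}\label{lim}
|g(x)|\to|g|_\cE\quad\hbox{uniformly as } r(x)\to1.
\end{equation}
Indeed, if $g\in R$ and its reduction has finite order $i$ at $\bar x$, then $|g(x)|=r(x)^i$ for $r(x)$ close to $1$. All radii below are chosen in $p^\Q$.

\begin{lemm}\label{growth}
Let $\cW$ be the bundle obtained from $\cV_\alpha$ by a representation of $G$ without non-zero invariant vectors, and let $M\ge1$. There are $\rho<r_0<1$ with the following property. If $r(x)\ge r_0$ and $v=\sum v_j(t-t(x))^j$ is a horizontal section of $\cW$ with $0\ne v_0\in F^0$, then
$$
\max_j|v_j|\rho^j>\max_{j<M}|v_j|\rho^j.
$$
\end{lemm}
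\begin{proof}
The generic slopes of $\cV_\alpha$ are $0,1,\ldots,n-1$. To see this, note that away from the cusps the Newton polygon lies on or above the Hodge polygon, with the same end points, by (\ref{comp}) and weak admissibility. At a cusp above $0$ we have $N^{n-1}\ne0$ and $N\varphi=p\varphi N$, so consecutive slopes differ by one and the two polygons coincide. Finally, the Newton polygon can only rise under specialization.

Write $v_j=A_j(x)v_0$, where the $A_j$ are matrices over the fraction field of $R$. Let $\mathcal B\subset\cW_\cE$ be the space of vectors $w$ with $\sup_j|A_jw|<\infty$, that is, the space of bounded horizontal sections on the generic disc. We claim that $\mathcal B\cap F^0=0$.

For this we may assume that the representation is irreducible. Then $\cW$ is irreducible as an overconvergent $F$-isocrystal on the complement of the cusps, since a subobject extends over the cusps (\cite{ke} Theorem 6.4.5) and is then algebraic by GAGA. N. Tsuzuki \cite{ts} proved that an irreducible overconvergent $F$-isocrystal on a curve is pure of bounded quotient: its bounded solutions on the generic disc have a single slope. We apply this to the dual of $\cW$. The part of $\cW_\cE$ of smallest slope is a pure submodule, hence bounded, and so it is equal to $\mathcal B$. As the slopes of $\cV_\alpha$ are distinct, the slope cocharacter of $G$ is regular, and $\mathcal B$ is a lowest weight line. This line is stable under the connection. The largest such subspace of $F^0\neq\cW$ is defined over the function field of $C$, so it is zero. This proves the claim.

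Let $a>1$. The lattices $\{w\in F^0_\cE:|A_jw|\le1\hbox{ for }j\le J\}$ decrease with $J$ and have zero intersection. Since $\cE$ is complete and discretely valued, they shrink to zero uniformly (Chevalley's lemma). So for some $J$ the map $A=(A_0,\ldots,A_J)$ on $F^0_\cE$ has a left inverse of norm $\le1/a$. Approximate it by a matrix $L$ over the fraction field of $R$ with $|L|\le1/a$ and $|LA-1|<1$. By (\ref{lim}), for $r(x)$ close to $1$,
$$
\max_{j\le J}|v_j|\ge\tfrac a2|v_0|,\qquad\max_{j<M}|v_j|\le a_0|v_0|,
$$
where $a_0=2\max_{j<M}|A_j|_\cE$. Take $a>4a_0$, then $\rho$ with $\rho^J\ge\frac12$, and then $r_0>\rho$ close to $1$.
\end{proof}

\begin{lemm}\label{cluster}
For every $k$ there are $\rho<r_0<1$ such that each special $x$ with $r(x)\ge r_0$ has at least $k$ conjugates over $K$ in the disc $|t-t(x)|\le\rho$.
\end{lemm}
\begin{proof}
Let $w$ be the component of $\det\h_\alpha(x)$ in the complement of the $G$-invariants. It is non-zero and $Nw=0$. So $v=Tw$ is a horizontal section on the whole residue disc, it is defined over $K$, and $v(x)\in F^0$.

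By Lemma \ref{h} we have $\varphi^fw=\lambda w$ with $\lambda\in K$. Hence $\lambda v(t)=P(t)\,v^{\sigma^f}(t^q)$, where $P\in GL(R[\frac1p])$ is the Frobenius matrix. At the center this gives $|\lambda|^{-1}\le|P^{-1}|$. Let $|\cdot|_r$ be the supremum norm on the disc of radius $r$ about the center. We obtain
\begin{equation}\label{double}
|v|_{r^{1/q}}\le b\,|v|_r\qquad(\tfrac1p\le r<1),
\end{equation}
with a constant $b>1$ which does not depend on $x$.

Given $M$, choose $\rho<r_0$ by Lemma \ref{growth} for all charts and all $l$, with $r_0>\frac1p$. Suppose $r=r(x)\ge r_0$. Let $e$ be the number of conjugates of $x$ over $K$. Since $r^e\in|K^\times|$, we have $r^e\le\frac1p$. Let $e_1$ of them lie in the disc $D$ of radius $\rho$ about $x$. Then $D$ has $e/e_1$ disjoint conjugates, all within distance $r$ of the center.

Choose an $\mathcal O_K$-linear combination $g$ of the coordinates of $v$ with $|g|_r=|v|_r$ and $\sup_D|g|=\sup_D|v|$. This is possible because each condition excludes only a proper submodule. By Lemma \ref{growth} and the Newton polygon, $g$ has at least $M$ zeros in $D$, and hence in each conjugate of $D$. Therefore (\ref{double}) gives
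$$
b\ \ge\ \frac{|g|_{r^{1/q}}}{|g|_r}\ \ge\ r^{-(1-\frac1q)Me/e_1}\ \ge\ p^{M/2e_1}.
$$
For $M$ large enough this forces $e_1\ge k$.
\end{proof}

\subsection{The field generated by the special points}
\begin{prop}\label{local}
All special points lie in one finite extension of $\Q_p$.
\end{prop}
\begin{proof}
Put $k=2^{\dim\g}$, which bounds the rank of $\cW_\alpha$ for every $l$, and put $k'=2m^2k$. Any $k'$ distinct points of $C$ contain $k$ points $x_i$ for which the pairs $(\alpha,z(x_i))$ are pairwise unrelated. Choose $\rho<r_0$ by Lemma \ref{cluster} for $k'$.

Since $\Q_q$ has finitely many extensions of each degree, it suffices to show that only finitely many special $x$ have degree $\ge k'$ over $\Q_q$. To each such $x$ we attach $k$ unrelated conjugates $x_i$, lying in one of finitely many families of the type considered in Corollary \ref{fin}, with $Y=\PP(E)$.

1. Suppose $r(x)\ge r_0$. Take the $x_i$ from Lemma \ref{cluster}. Let $Z$ be the space of tuples $(x,x_1,\ldots,x_k)$ in a common residue disc of a chart, with $|t(x_i)-t(x)|\le\rho$. If the chart contains a cusp we also require $|t(x)|\ge r_0$. Let $E=x^*\cW_\alpha$ and let $u_i$ be parallel transport.

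If $r(x)<r_0$, we take unrelated conjugates $x_i=\tau_ix$ with $\tau_i$ of degree $fj_i$, $0\le j_i<k'$. They exist because the $q$-Frobenius permutes the inertia orbits of the conjugates of $x$ cyclically. There are two cases.

2. Suppose that $\bar x$ is not a cusp. Then $x_i$ lies within distance $r_0$ of the image of $x$ under the $j_i$-th power of the Frobenius lift. Let $Z$ be the space of all tuples with this property, where $x$ runs over a chart with the residue disc of the cusp removed. Let $E=x^*\cW_\alpha$, and let $u_i$ be the inverse of Frobenius followed by parallel transport.

3. Suppose that $\bar x$ is a cusp. Let $Z$ be the product of $k$ closed discs of radius $r_0$ about it. Let $E$ be the kernel of $N$ on $\bigwedge^l\g(H_\alpha(\bar x))$, and $u_i=T(x_i)\Phi^{-fj_i}$.

In each case the tuple and $\det\h_\alpha(x)$ define a $2$-good point, by Lemmas \ref{codim} and \ref{h}. By Corollary \ref{fin}, some conjugate of $x$ lies in a fixed finite set.
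\end{proof}

\subsection{A criterion for finiteness}\label{crit}
The Weil group acts on pairs by $\tau(\beta,z)=(p^{-\deg\tau}\beta,\tau z)$. For a special $x$ with $z=z(x)$, let $d(x)$ be the number of classes of related pairs in the orbit of $(\alpha,z)$.

Choose $\tau$ of least positive degree $j=j(x)$ with $\tau z=z$ and $p^j\alpha\equiv\pm\alpha$. Comparing indices of stabilizers we find
\begin{equation}\label{jd}
j(x)\le d(x),\quad\hbox{or}\quad j(x)\le2d(x)\ \hbox{ if }\alpha_1=\cdots=\alpha_n.
\end{equation}
We have $\tau x=\delta x$ for some $\delta\in\Delta$. If $p^j\alpha\equiv\alpha$, a suitable permutation $s$ gives a linear map
\begin{equation}\label{psi}
\psi:\ H_\alpha(\bar x)\xrightarrow{\ \delta\ }H_\alpha(\tau\bar x)\xrightarrow{\ s\ }H_{p^{-j}\alpha}(\tau\bar x)\xrightarrow{\ \Phi^j\ }H_\alpha(\bar x),
\end{equation}
and we put $\phi_x=\Ad\,\psi$. Otherwise we insert the duality $\g_\alpha\cong\g_{-\alpha}$ in (\ref{psi}). This gives an outer automorphism $\phi_x$ of $\mathfrak{sl}_n$, whose square is $\Ad\,\psi$ for a map (\ref{psi}) attached to $\tau^2$. In both cases $\phi_x$ preserves $\h_\alpha(x)$, by Lemma \ref{h}.

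\begin{prop}\label{criterion}
Suppose that for each special $x$ there is an admissible $\phi_x$-stable subalgebra $\n\supset\h_\alpha(x)$ over $\C_p$ with
\begin{equation}\label{ineq}
\dim(\g/\n)^{\phi_x}\le d(x)\,(c(\n)-1).
\end{equation}
Then there are only finitely many special points.
\end{prop}
\begin{proof}
Represent the $d=d(x)$ classes by elements $\tau_i$ of degrees $0\le j_i<d$, and put $x_i=\tau_ix$, $\beta_i=p^{-j_i}\alpha$. By Proposition \ref{local} there are finitely many possibilities for $\bar x$, $d$, the $j_i$ and $\phi_x$, and the $x_i$ lie in closed discs of a fixed radius $<1$. There are also finitely many conjugacy classes of $\n$, because $\n$ is the sum of a semisimple subalgebra and a Cartan subalgebra of its centralizer. Fix all these data and put $c=c(\n)$.

Embed the conjugacy class of $\n$ in $\PP(\bigwedge^l\g(H_\alpha(\bar x)))$ and consider the fixed locus of $\phi_x$ in it. Its tangent space at $\n$ is contained in $(\g/\n)^{\phi_x}$. Let $E=\ker N$, and let $Y_0$ be the intersection of $\PP(E)$ with the closure of the components of the fixed locus which have dimension $\le d(c-1)$. By (\ref{ineq}), $Y_0$ contains $\det\n$.

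Let $Z$ be the product of the $d$ closed discs and $u_i=T(x_i)\Phi^{-j_i}$. Since $\Phi^{-j_i}\n$ contains $\h_{\beta_i}(x_i)$, the point $(x_1,\ldots,x_d,\det\n)$ is $c$-good. Corollary \ref{fin} finishes the proof.
\end{proof}

\section{Hypergeometric families of large order}\label{s4}
\subsection{Eigenvalues of Frobenius}
Let $\mu(\psi)$ denote the largest algebraic multiplicity of an eigenvalue of $\psi$.

\begin{lemm}\label{mult}
Let $\psi$ be a map (\ref{psi}) attached to any $\tau$ of degree $j\ge1$ with $\tau z=z$ and $Q\alpha\equiv\alpha$, where $Q=p^j$. If $\bar x$ is not above $\infty$, then
$$
\mu(\psi)\le\frac n{k+1}+2Q^{k/2}+1\qquad\hbox{for every }k\ge1.
$$
If $\bar x$ is above $\infty$, then $\mu(\psi)$ is at most the number of orbits of multiplication by $Q$ on the set $\{\alpha_1,\ldots,\alpha_n\}\subset\Q/\Z$.
\end{lemm}
\begin{proof}
We first pass to $\ell$-adic cohomology, $\ell\ne p$. Under (\ref{comp}), $\psi$ is the composite of $s$ with the Weil--Deligne operator $\varphi^j\tau^{-1}$, up to a factor $\exp(aN)$ which does not change the eigenvalues. T. Ochiai \cite{oc} proved that, for a smooth proper variety over a $p$-adic field, the alternating trace of such a Weil element is the same integer on $\Dp$ and on $\ell$-adic cohomology. By resolution and additivity this holds for the cohomology with compact supports of any variety. We apply it to the unramified twists of $U_z$ by permutations and elements of $\mu_m^n$. As our eigenspace lives in one degree, it follows that $\psi$ has the same characteristic polynomial as the corresponding $\ell$-adic operator, for compatible embeddings of $\Q(\zeta_m)$.

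After the twist by $s$, $V_\alpha$ is a lisse sheaf on $S$ over $\Z_Q$, tame along $0,1,\infty$. By Abhyankar's lemma our operator is a geometric Frobenius element, at the point $\bar z\in\PP^1(\F_Q)$, of the reduction of this sheaf.

At $\bar z=0$ it conjugates a regular nilpotent into its multiple by $Q^{\pm1}$, so its eigenvalues are distinct. At $\bar z=\infty$ it permutes the Jordan blocks of the local monodromy, with the same cycles as multiplication by $Q$. For a cycle of length $l$, its $l$-th power has distinct eigenvalues on each block, for the same reason as before. So the operator has distinct eigenvalues on the sum of the blocks of a cycle.

Let $\bar z\in\F_Q^\times$. The trace of the $i$-th power of Frobenius on the stalk at $\bar z$ is
\begin{equation}\label{sum}
t_i(\bar z)=(-1)^{n-1}\sum_{x\in A^\times,\ \mathrm{Nm}(x)=\bar z}\chi(1-x).
\end{equation}
Here $A$ is the \'etale algebra of degree $n$ over $\F_{Q^i}$ defined by $s^i$, and $\chi$ is a character of $A^\times$, extended by zero, which is non-trivial on each field factor. For a character $\eta$ of $\F_{Q^i}^\times$, the sum $\sum_at_i(a)\eta(a)$ is up to sign a product of Jacobi sums, one for each factor of $A$. So its absolute value is at most $Q^{in/2}$. Fourier inversion gives $|t_i(\bar z)|\le Q^{in/2}$.

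For $\bar z=1$ the stalk is the space of inertia invariants, which has dimension $n-1$ (\cite{ka} \S8.4). Divide the eigenvalues on the stalk by $Q^{(n-1)/2}$. The resulting numbers $\lambda$ satisfy $|\lambda|\le1$, with equality for all but at most one of them, and $|\sum\lambda^i|\le Q^{i/2}$. The Fej\'er kernel
$$
1+2\,\mathrm{Re}\sum_{i=1}^k\Big(1-\frac i{k+1}\Big)w^i
$$
is non-negative for $|w|\le1$ and equals $k+1$ at $w=1$. Let $\lambda_0$ be an eigenvalue of absolute value one and multiplicity $\mu_0$. Summing the kernel over the numbers $w=\lambda/\lambda_0$ we get $(k+1)\mu_0\le n+2kQ^{k/2}$. The stalk misses at most one eigenvalue of $\psi$, and the lemma follows.
\end{proof}

For the point at infinity we must choose $p$ with some care. From now on the symbols $O$ and $o$ refer to $n\to\infty$ and are uniform in all other data.

\begin{lemm}\label{prime}
Suppose that $u^4\alpha\equiv\alpha$ for all $u$ prime to $m$. For large $n$ there is a prime $p\le n^{3/5}$, $p\nmid m$, such that only $o(n)$ elements of the set $\{\alpha_1,\ldots,\alpha_n\}\subset\Q/\Z$ are fixed by $p^6$.
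\end{lemm}
\begin{proof}
Let $b$ run over the distinct denominators of the $\alpha_i$, and let $g(b)$ be the number of fourth powers in $(\Z/b)^\times$. Then $\sum g(b)\le n$. Since $g(b)\gg b^{2/3}$, we have $b\le n^2$. Also $g(b)\ge\sum(\ell-1)/4$, where $\ell$ runs over the primes $\ell\geq 7$ dividing $b$. Hence $m$ has $O(\sqrt n)$ prime factors, and there are $\gg n^{3/5}/\log n$ primes $p\le n^{3/5}$ not dividing $m$.

At most $n^{2/3}$ elements of $\Q/\Z$ have denominator $\le n^{1/3}$. For $n^{1/3}<b\le n^2$ there are $n^{o(1)}$ sixth roots of unity modulo $b$, so at most $n^{4/15+o(1)}$ of our primes satisfy $p^6=1\bmod b$. On average over $p$, at most $n^{2/3+o(1)}$ elements are therefore fixed.
\end{proof}

\subsection{Decomposition under an admissible subalgebra}
For an automorphism $\phi$ of $\g\subset\End(V)$, $\dim V=n$, put
$$
\theta(\phi)=\frac{\mu(\psi)}n\ \hbox{ if }\phi=\Ad\,\psi,\qquad
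\theta(\phi)=\frac{\mu(\psi)}{2n}\ \hbox{ if $\phi$ is outer and }\phi^2=\Ad\,\psi.
$$

\begin{lemm}\label{lie}
Let $\h$ be admissible and stable under $\phi$. There is an admissible $\phi$-stable $\n\supset\h$ such that, with $\m=\g/\n$ and $\theta=\theta(\phi)$,
$$
\dim\m^\phi\le(\tfrac32\theta+o(1))\dim\m,\qquad c(\n)-1\ge(\tfrac12-o(1))\dim\m.
$$
\end{lemm}
\begin{proof}
In estimating fixed spaces we may replace $\phi$ and $\psi$ by their semisimple parts. The centralizer $\mathcal Z$ of $\psi$ in $\End(V)$ is then a product of matrix algebras, and $\dim\mathcal Z\le\mu(\psi)n$. If $\g\ne\mathfrak{sl}_n$, or if $\phi$ is outer, $\g^\phi$ lies in an eigenspace of an anti-involution of $\mathcal Z$. Such a space has dimension $\le\frac12(\dim\mathcal Z+n)$. So in all cases
\begin{equation}\label{cent}
\dim\g^\phi\le\theta\dim\g+O(n).
\end{equation}

A reductive algebra $\n\supset\h$ is self-normalizing, because $(\g/\n)^\h$ is a quotient of $(\g/\h)^\h=0$. A Hodge element $X$ has distinct eigenvalues, so $\dim\m^X\le n$. This gives the bound for $c(\n)$ whenever $\dim\m\gg n^2$.

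The commutant of $\h$ in $\End(V)$ commutes with a Hodge element. It is therefore spanned by orthogonal idempotents $e_1,\ldots,e_h$, whose images are the irreducible constituents of $V$. They are permuted by the automorphism of $\End(V)$ which extends $\phi$, or in the outer case by the anti-automorphism which extends $-\phi$. If $\g\ne\mathfrak{sl}_n$ they are also permuted by the adjoint map. Let $\Pi$ be the group generated by these permutations.

1. {\it $\Pi$ is not transitive.} Then some $\Pi$-invariant idempotent $e$ defines a decomposition $V=V_1\oplus V_2$ with $0<\dim V_1=k<n$. Let $\n$ be the centralizer of $e$. Then $\m\cong\Hom(V_1,V_2)\oplus\Hom(V_2,V_1)$ for $\mathfrak{sl}_n$, and $\m\cong\Hom(V_1,V_2)$ otherwise. An outer $\phi$ exchanges the two summands. Let $a_\lambda$ and $b_\lambda$ be the multiplicities of the eigenvalue $\lambda$ of $\psi$ on $V_1$ and $V_2$. Since $ab/(a+b)$ is concave and homogeneous,
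$$
\dim\Hom(V_1,V_2)^\psi=\sum a_\lambda b_\lambda\le\mu(\psi)\sum\frac{a_\lambda b_\lambda}{a_\lambda+b_\lambda}\le\frac{\mu(\psi)}nk(n-k).
$$
So $\dim\m^\phi\le\theta\dim\m$. Moreover $\m^X=0$ and $\dim\m\ge n-1$, which gives the bound for $c(\n)$.

2. {\it $\Pi$ is transitive and $h\ge3$.} Let $\n$ be the centralizer of all the $e_i$. They have equal ranks, so $\dim\m\ge\frac23\dim\g-O(n)$. Now use $\dim\m^\phi\le\dim\g^\phi$ and (\ref{cent}).

3. {\it $\Pi$ is transitive and $h=2$.} The centralizer $\n$ of $e_1$ is the fixed algebra of the involution $\Ad(e_1-e_2)$, which commutes with $\phi$, and $\dim\m=\frac12\dim\g+O(n)$. The $(-1)$-eigenspace of an involution of a reductive algebra has dimension at most $\frac12(\hbox{dimension}+\hbox{rank})$. Applied to $\g^\phi$ this gives $\dim\m^\phi\le\frac12\dim\g^\phi+O(n)\le\theta\dim\m+O(n)$.

4. {\it $h=1$.} We take $\n=\h$, which is semisimple and irreducible on $V$. If $\h$ is $\mathfrak{sp}_n$ or $\mathfrak{so}_n$ inside $\mathfrak{sl}_n$, it is the fixed algebra of a unique involution, and we argue as in case 3. Any other simple $\h$ has dimension at most $3n$, by the list of the smallest representations of the simple Lie algebras. If $\h$ is not simple, $V$ is a tensor product of two factors of dimension $\ge2$, and they are self-dual if $V$ is. Then $\dim\h\le\frac14\dim\g+O(n)$. In these last two situations we argue as in case 2.
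\end{proof}

\subsection{Proof of Theorem \ref{main}}
In each case we choose $p$ and verify (\ref{ineq}).

We begin with the second part. Take a prime $p$ congruent to $u$ modulo $m$. Then $d(x)\ge n^2>\dim\g$, so by Lemma \ref{codim} the inequality (\ref{ineq}) holds with $\n=\h_\alpha(x)$. If no such $u$ exists, then every $u$ satisfies $u^{2i\cdot n!}=1\bmod m$ for some $0<i<n^2$. This bounds the exponent of $(\Z/m)^\times$, and hence $m$, in terms of $n$.

For the first part let $n$ be large, and take $\n$ from Lemma \ref{lie}. If $d(x)\ge3$, the right side of (\ref{ineq}) is at least $(\frac32-o(1))\dim\m$ and the inequality holds. For $d(x)\le2$, Lemma \ref{lie} shows that it is enough to prove
\begin{equation}\label{goal}
\theta(\phi_x)\le\frac{d(x)}4+o(1),
\end{equation}
because $\frac32\cdot\frac14<\frac12$.

If $u^2\alpha\not\equiv\pm\alpha$ for some $u$, take $p$ congruent to $u$. Then $d(x)\ge3$ for all $x$ and we are done. So assume that $u^2\alpha\equiv\pm\alpha$ for all $u$.

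If all $\alpha_i$ are equal, this implies $7\nmid m$, and we take $p=7$. For $d(x)\le2$ we have $j(x)\le4$ by (\ref{jd}), so $Q\le7^8$ in Lemma \ref{mult}. Letting $k$ grow slowly with $n$ we get $\theta(\phi_x)=o(1)$.

Otherwise take $p\le n^{3/5}$ from Lemma \ref{prime}. Apart from $o(n)$ exceptions, the elements of $\{\alpha_1,\ldots,\alpha_n\}$ have orbits of length $\ge4$ under $p$, and of length $\ge2$ under $p^2$. Lemma \ref{mult}, with $k=3$ and $k=1$ respectively, gives at every $\bar x$
$$
\mu(\psi)\le\frac n4+o(n)\ \hbox{ if }Q=p,\qquad\mu(\psi)\le\frac n2+o(n)\ \hbox{ if }Q=p^2.
$$
If $j(x)=1$ we obtain $\theta(\phi_x)\le\frac14+o(1)$, from the first bound when $\phi_x$ is inner and from the second when it is outer. If $j(x)=2$ we obtain $\theta(\phi_x)\le\frac12+o(1)$, from the second bound when $\phi_x$ is inner and by definition when it is outer. As $j(x)\le d(x)$, this proves (\ref{goal}). \qed

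\begin{proof}[Proof of Corollary \ref{cor}]
Under the first hypothesis $\cG_z$ is the Mumford--Tate group, so the Hodge locus is the set of special points.

For the second part let $z$ be algebraic and not special, with $0<|z|<1$. The numbers $(2\pi i)^{n-1}F^{(k)}(\alpha|z)$, $0\le k<n$, are the values of a non-zero cycle $\gamma\in V_\alpha(z)^*$ on an algebraic de Rham basis. By the period conjecture, an algebraic relation between periods persists when the period matrix is translated by the identity component of $\cG_z$. The derived group of this component fixes $2\pi i$ and acts on $V_\alpha(z)$ through $SL_n$, $Sp_n$ or $SO_n$. By irreducibility the orbit of $\gamma$ lies in no affine hyperplane. For the first two groups it is dense.
\end{proof}

\section{Other examples}\label{s5}
Congruences give a second way to bound $\mu(\psi)$, which also works for small $n$. We use it to prove the third part of Theorem \ref{main}. Let $m\ge11$ be prime, $n=m-1$ and $\alpha=(\frac1m,\ldots,\frac{m-1}m)$. Then $\g=\mathfrak{sp}_n$. Let $p$ be a prime which is a primitive root modulo $m$.

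We take $\ell=m$ in the proof of Lemma \ref{mult}. The permutations $s$ are unique here, so all the twisted sheaves come from one sheaf over $\F_p$. Over $\F_Q$, $Q=p^j$, the algebra $A$ in (\ref{sum}) is a product of $h=\gcd(j,n)$ fields with $Q^{n/h}$ elements, and $\chi$ is trivial modulo $1-\zeta_m$. By inclusion and exclusion, the trace of Frobenius at any point of $S(\F_Q)$ is congruent to
$$
-\frac{(Q^{n/h}-2)^h-(-1)^h}{Q-1}.
$$
Modulo $m$ this is $n$ if $Q=1\bmod m$, and $0$ otherwise. In both cases it is $1+Q+\cdots+Q^{n-1}$. Since $n<m$, the theorems of Chebotarev and Brauer--Nesbitt show that the reduction of the sheaf modulo $1-\zeta_m$ has the constituents $\F_m(-i)$, $0\le i<n$. So at every $\bar x$, including the cusps, the eigenvalues of $\psi$ reduce to $1,Q,\ldots,Q^{n-1}$. Hence $\mu(\psi)\le h\le j(x)\le d(x)$.

At most two generalized eigenspaces of a symplectic similitude are paired with themselves. With $\n=\h_\alpha(x)$ we therefore have
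$$
\dim(\g/\n)^{\phi_x}\le\tfrac12n\mu(\psi)+\mu(\psi)\le d(x)\,\frac{n+2}2.
$$
On the other hand $c(\n)\ge n-2$. If $\n$ is reducible on $V$, it lies in some $\mathfrak{sp}_k\oplus\mathfrak{sp}_{n-k}$ or in $\mathfrak{gl}_{n/2}$, so $c(\n)$ is at least $k(n-k)/2$ or $n(n+2)/8$. If it is irreducible, then $\dim\n\le\max(3n,\ 3+n(n+2)/8)$ as in case 4 of Lemma \ref{lie}, and so $2c(\n)\ge n^2/2-\dim\n\ge2n-4$. Since $(n+2)/2\le n-3$ for $n\ge10$, the inequality (\ref{ineq}) holds. This completes the proof of Theorem \ref{main}.

\begin{rem}\rm
The adjoint local system of the Dwork family is isomorphic to the pull-back of $\g_\alpha$, see \cite{ka2}. As an isomorphism of Lie algebras this is unique, so it is compatible with all realizations and all conjugations, and is an absolute Hodge cycle. The special points are therefore the same whether they are defined by (\ref{fam}) or by the Dwork hypersurfaces.
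\end{rem}

\end{document}
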